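\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\e{\varepsilon}
\def\A{{\mathcal A}}
\def\F{{\mathcal F}}
\def\PP{{\mathcal P}}
\def\dist{{\rm dist}}
\def\vol{{\rm vol}}
\def\ch{{\rm ch}}
\def\SL{{\rm SL}}

\title{Smooth models for ergodic flows of low complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every aperiodic ergodic flow whose orbit complexity up to time $h$ is $\exp(h^{o(1)})$ is isomorphic to a $C^\infty$ volume preserving flow on any given closed connected manifold of dimension at least three. As an application, the horocycle flow of the modular surface and every Diophantine linear flow have smooth models on the three-sphere. The first of these examples solves a realization problem listed by Fayad and Katok.
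\end{abstract}

\maketitle

\section{Introduction}
A smooth model of a measure preserving system is an isomorphic $C^\infty$ system that preserves a smooth positive volume on a compact manifold. The smooth realization problem, which goes back to von Neumann, asks which systems have one. Finite entropy is necessary by a theorem of Kushnirenko \cite{Ku}. It is not sufficient: the recent preprint \cite{OAI} gives an ergodic transformation of zero entropy without a smooth model.

General positive results are known when part of the requirement is dropped. Lind and Thouvenot \cite{LT} realize every ergodic transformation of finite entropy on a torus, with a measure that need not be smooth. Arnoux, Ornstein and Weiss \cite{AOW} realize aperiodic flows smoothly, on surfaces that need not be compact.

For the problem itself, the main tool has been the method of Anosov and Katok \cite{AK}. It gives nonstandard models of all Liouville rotations \cite{FSW} and models of circular systems \cite{FW}, but it needs extremely fast periodic approximation. Diophantine and mixing systems lie outside its usual scope. Fayad and Katok \cite[Section 7]{FK} list several concrete systems for which a smooth model is sought. One is the time-one map of the horocycle flow of the modular surface, whose natural phase space is not compact.

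In this paper, we give a sufficient condition that involves only the number of distinguishable orbits. To our knowledge it is the first of this kind, and it covers the modular horocycle flow.

The idea comes from the work of Murakami \cite{Mu}, who collapsed a closed orbit of a suspended horseshoe to a singularity of a smooth flow and proved that shadowing survives. The reason \cite[Lemma 5.1]{Mu} is that an orbit approaching the singularity stays there so long that a mismatch of phase can be removed by a negligible change of speed. We use this mechanism at infinitely many scales. Our flow has nested boxes shrinking to a singularity. A typical orbit visits the $m$th box once in a time of order $H_m$ and needs a time $H_m^{1-o(1)}$ to cross it. During this slow passage, a $C^\infty$-small change of the vector field resets the phase of the orbit and also chooses where it goes next.

Let $\psi$ be a measurable flow preserving a Borel probability measure $\nu$ on a complete separable metric space $Y$. Let $N(h)$ be the least number of measurable sets, each of diameter at most $1/h$ for
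\[
\dist_h(y,y')=\sup_{0\le t\le h}\dist(\psi^ty,\psi^ty'),
\]
whose union has measure at least $1-1/h$. We say that $\psi$ has {\it low complexity} if, for every $\e>0$, we have $N(h)\le\exp(h^\e)$ for all large $h$. This is a quantitative relative of slow entropy \cite{KT}.

\begin{thm}\label{thm.main}
Let $M$ be a closed connected manifold of dimension at least three with a smooth positive probability volume. Every aperiodic ergodic flow of low complexity is isomorphic to a $C^\infty$ flow on $M$ preserving this volume.
\end{thm}

\begin{cor}\label{cor.ex}
Each of the following flows has a smooth model on every such $M$:
\begin{enumerate}
\item the horocycle flow on $\SL(2,\R)/\Gamma$ for any lattice $\Gamma$, such as $\SL(2,\Z)$;
\item every aperiodic ergodic flow with discrete spectrum;
\item every aperiodic ergodic nilflow, and every ergodic directional flow on a compact translation surface;
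\item the suspension, with constant roof, of every aperiodic ergodic measure on a subshift with at most $\exp(h^{o(1)})$ words of length $h$.
\end{enumerate}
\end{cor}

\begin{rk}
Taking time-one maps in (1) solves the problem from \cite{FK} mentioned above. By (2), every ergodic translation of $\T^l$ with $l\ge2$, Diophantine or not, is isomorphic to a volume preserving diffeomorphism of $S^3$. We do not treat transformations that embed in no flow, such as the adding machine. Our models have degenerate nonisolated singularities, and we do not claim that the complexity bound is optimal.
\end{rk}

The passage through a box is built by a second theorem. Let $d\ge2$ and $Q=(0,1)^d$. Fix a smooth $W:\R\to[0,1]$ that vanishes on $(-\infty,0]$, is convex on $[0,1/2]$, has $W'>0$ on $(0,1)$, and satisfies $W(1-x)=1-W(x)$. A {\it profile} is a function
\[
U(x)=\sum_{l=0}^{q-1}w_lW(qx-l),\qquad q\le4,\quad w_l\ge0,\quad \sum w_l=1.
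\]
The profile $W$ is called {\it plain}. A $d$-tuple $U$ of profiles defines the vertical field $X_U=U_1'(x_1)\cdots U_d'(x_d)\,\partial_t$ on $\R^d\times\R$. In the {\it flux coordinates} $u_i=U_i(x_i)$, its flux through a horizontal plane is Lebesgue measure on $Q$.

A {\it cube of order $I$} is a dyadic subcube of $Q$ of side $2^{-I}$. A {\it permutation of order $I$} permutes these cubes by translations. A function or map on $Q$ has {\it depth} at most $D\ge1$ if, for every $s\ge1$, it is $2^{Ds}$-Lipschitz on a set of measure at least $1-2^{-s}$.

\begin{thm}\label{thm.box}
There are positive constants $c_0,C,C_r$, depending only on $d$, $W$ and the index $r$, with the following property. Let $U^-,U^+$ be $d$-tuples of profiles, and let $I,R\ge1$ and $K\ge2IR$ be integers. Let $g$ be a permutation of order $I$, and let $c:Q\to[1/K,c_0]$ be constant on cubes of order $I$. Then there is a smooth divergence free field on $\R^d\times[0,1]$, vanishing outside $Q\times[0,1]$ and equal to $X_{U^-}$ near the bottom and to $X_{U^+}$ near the top, such that:
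\begin{enumerate}
\item orbits from the bottom to the top fill $Q\times[0,1]$ up to a null set, and their holonomy in flux coordinates is $g$ almost everywhere;
\item the transit time differs from $c$ by at most $2^{-K}$ outside a set of measure $1/K$;
\item the $C^r$ norm of the field is at most $K^{C_r}$ for $r\le R$;
\item the transit time has depth at most $CIR\log^2K$.
\end{enumerate}
\end{thm}

The point is that the bound in (3) is polynomial in $I$, although $g$ and $c$ are arbitrary on $2^{dI}$ cubes.

\section{Preliminaries}\label{sec.pre}
Here we list the properties that identify a flow, and reduce Theorem \ref{thm.main} to a construction. Distances between laws are in total variation.

A {\it scheme} consists of the following data for $m\ge2$: heights $h_m\to\infty$, integers $J_m\ge1$, finite sets of labels $\A_m$ with probability vectors $p_m$, and maps
\[
o_m:\A_{m+1}\to[0,h_{m+1}-J_mh_m],\qquad
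\ch_m:\A_{m+1}\times\{0,\dots,J_m-1\}\to\A_m .
\]
We require
\begin{equation}\label{eq.scheme}
\sum_m(1-J_mh_m/h_{m+1})<\infty .
\end{equation}
This is an approximate form of cutting and stacking. An orbit piece of length $h_{m+1}$ with label $a$ should contain, from time $o_m(a)$ on, $J_m$ consecutive pieces of length $h_m$ with labels $\ch_m(a,j)$.

A flow $\psi$ on $(Y,\nu)$ {\it follows} the scheme if there are sets $B_m\subset Y$ with probability measures $\sigma_m$, maps $\ell_m:B_m\to\A_m$, and a summable sequence $e_m$ as below. We give $B_m\times[0,h_m]$ the product of $\sigma_m$ and the uniform law.
\begin{enumerate}
\item[\bf(P1)] The map $(y,t)\mapsto\psi^ty$ on $B_m\times[0,h_m]$ is injective outside a set of measure $o(1)$, and its law tends to $\nu$. The law of $\ell_m$ is within $o(1)$ of $p_m$.
\item[\bf(P2)] There are maps $y\mapsto y_j$ from $B_{m+1}$ to $B_m$, for $0\le j<J_m$, with the following property. If $y$ has law $\sigma_{m+1}$ and $j$ is independent and uniform, then the law of $y_j$ is within $e_m$ of $\sigma_m$. Moreover, with $a=\ell_{m+1}(y)$ and with probability at least $1-e_m$,
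\[
\ell_m(y_j)=\ch_m(a,j),\qquad y_j=\psi^sy\ \text{ for some $s$ with }|s-o_m(a)-jh_m|\le e_m .
\]
\item[\bf(P3)] For each bounded measurable $F$ there are functions $f_m$ such that the $L^1$ norm of $F(\psi^ty)-f_m(\ell_m(y),t)$ on $B_m\times[0,h_m]$ tends to zero.
\end{enumerate}

We will iterate {\bf(P2)} as follows. Let $m<N$ and let $y$ have law $\sigma_N$. Choose $j_i\in\{0,\dots,J_i-1\}$ for $m\le i<N$ and $t_m\in[0,h_m]$, independently and uniformly. Put $a_N=\ell_N(y)$, $a_i=\ch_i(a_{i+1},j_i)$, and
\begin{equation}\label{eq.descent}
t=t_m+\sum_{i=m}^{N-1}\bigl(o_i(a_{i+1})+j_ih_i\bigr).
\end{equation}
The pair $(a_N,t)$ determines $t_m$ and all the $j_i$. Below, $o(1)$ refers to $m\to\infty$, uniformly in $N$. By \eqref{eq.scheme}, the law of $(y,t)$ is within $o(1)$ of that on $B_N\times[0,h_N]$. The iterated point $y^{(m)}\in B_m$ has law within $o(1)$ of $\sigma_m$. With probability $1-o(1)$ it has label $a_m$ and
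\begin{equation}\label{eq.descent2}
\psi^ty=\psi^{t_m+\e}y^{(m)},
\end{equation}
where $\e=o(1)$ does not depend on $t_m$.

\begin{pro}\label{pro.iso}
Two flows that follow the same scheme are isomorphic.
\end{pro}
\begin{proof}
Mark the objects of the second flow by primes. Couple $y\in B_N$ and $y'\in B_N'$ so that their labels agree with probability $1-o(1)$. Let $\lambda_N$ be the law of $(\psi^ty,\psi'^ty')$, with $t$ uniform in $[0,h_N]$. Its marginals tend to $\nu$ and $\nu'$, and it is invariant under the time-$s$ map of the product flow up to $2|s|/h_N$. Hence a subsequence converges, on products of bounded measurable functions, to a joining $\lambda$.

Let $F$ be bounded and Lipschitz along orbits; such functions are dense in $L^2(\nu)$. In {\bf(P3)} we may take for $f_m(a,t)$ the mean of $F(\psi^ty)$ over the label $a$. This function has the same bounds as $F$. By {\bf(P1)}, there are uniformly bounded functions $F_m'$ on $Y'$ such that $F_m'(\psi'^ty')=f_m(\ell_m'(y'),t)$ outside a subset of $B_m'\times[0,h_m]$ of measure $o(1)$. Apply \eqref{eq.descent2} to both flows, with the same $j_i$ and $t_m$. We get
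\[
\int|F(x)-F_m'(x')|^2\,d\lambda_N=o(1)\qquad(m\to\infty)
\]
uniformly in $N>m$, and hence the same for $\lambda$. So $F$ agrees $\lambda$-almost everywhere with a function of $x'$. By symmetry, $\lambda$ identifies the two $\sigma$-algebras, and it is the graph of an isomorphism.
\end{proof}

Theorem \ref{thm.main} is therefore reduced to the following statement.

\begin{pro}\label{pro.main}
Let $\psi$ and $M$ be as in Theorem \ref{thm.main}. There is a $C^\infty$ vector field $X$ on $M$, preserving a smooth positive volume, whose flow $\phi$ follows the same scheme as $\psi$.
\end{pro}

Indeed, by Moser's theorem \cite{Mo}, two smooth positive probability densities on a closed connected manifold differ by a diffeomorphism.

\begin{proof}[Proof of Corollary \ref{cor.ex}]
We check low complexity. Horocycle flows and nilflows expand distances at most polynomially, so balls of radius $h^{-C}$ have $\dist_h$-diameter at most $1/h$. After removing cusp neighborhoods of total measure $1/h$, if there are any, $h^{O(1)}$ such balls cover the space.

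A flow in (2) is a translation flow on a closed subgroup of $\T^{\mathbb N}$. It is isometric for $\sup_j2^{-j}|x_j-x_j'|$, so $\log N(h)=O(\log^2h)$.

On a translation surface, the points that come within $h^{-3}$ of a cone point before time $h$ have measure $O(h^{-2})$. Around every other point, a ball of radius $h^{-4}$ moves isometrically.

In (4), with the Bowen--Walters metric, it suffices to record a word of length $O(h)$ and the height up to $h^{-2}$.
\end{proof}

From now on $\dim M=d+1$. For a large integer $A$, fixed in Section \ref{sec.X}, put
\[
k_m=2^{dAm},\qquad H_m=k_1\cdots k_{m-1}.
\]
Then $\log H_m$ is comparable to $m^2$, and $k_m=H_m^{o(1)}$.

The remaining sections are arranged as follows. Section \ref{sec.towers} produces towers for $\psi$ with few labels. Section \ref{sec.X} constructs $X$ together with the scheme, and Section \ref{sec.verify} checks {\bf(P1)}--{\bf(P3)} for $\phi$. Section \ref{sec.box} proves Theorem \ref{thm.box}.

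\section{Towers of the given flow}\label{sec.towers}
The flux of a cross-section is the mean number of visits to it per unit time. The $\PP$-name of a point is the sequence of atoms of the partition $\PP$ visited by its iterates.

\begin{lem}\label{lem.section}
The flow $\psi$ is a special flow over an aperiodic ergodic automorphism $T$ of a probability space $Z$, with a roof $\varrho$ bounded between positive constants. There are finite partitions $\PP_1\le\PP_2\le\cdots$, together generating the $\sigma$-algebra of $Z$, such that:
\begin{enumerate}
\item $\varrho$ oscillates by at most $2^{-s}$ on each atom of $\PP_s$;
\item for large $s$, at most $\exp(2^{o(s)})$ $\PP_s$-names of length $2^s$ cover all but $2^{-s}$ of $Z$;
\item almost every $\PP_1$-name is aperiodic.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\F$ consist of the functions $F(y)=\int\kappa(t)f(\psi^ty)\,dt$. Here $f$ runs over a countable separating family of bounded Lipschitz functions, and $\kappa$ over a countable dense subset of $C_c^\infty(0,1)$. These functions separate points, and they are smooth along orbits with bounded derivatives.

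Fix $F_0\in\F$ that is not almost everywhere constant. There are a level $\alpha$ and $b_0>0$ such that $\{F_0=\alpha,\ F_0'>b_0\}$ has positive flux. The flux of $\{F_0=\alpha,\ F_0'>b\}$ is monotone in $b$. Choose $b\in(0,b_0)$ where it is differentiable, and call the points of this set {\it crossings}. As $F_0''$ is bounded, the gaps between crossings are at least $3\Delta_0$ for some $\Delta_0\in(0,1)$.

For any gap, the set of $\Delta\in[\Delta_0/2,\Delta_0]$ for which its length is within $\delta$ of $\Delta\Z$ has measure $O(\delta)$, uniformly in the gap. By Fubini and Borel--Cantelli, we can fix $\Delta$ so that such gaps have flux $O(\delta^{1/2})$. Let $Z$ consist of the crossings and of the points at times $\Delta,2\Delta,\dots$ after a crossing that precede the next crossing by at least $\Delta$. This gives a special representation with $\Delta\le\varrho\le2\Delta$.

Fix $f\in\F\cup\{\varrho\}$. We claim that, for large $H$, all but $1/H$ of $Z$ is covered by $\exp(H^{o(1)})$ sets on which each $f\circ T^i$, $0\le i<H$, oscillates by less than $1/H$.

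Put $h=H^{10}$. Outside a set of measure $O(1/h)$, a point of $Z$ has the form $\psi^ty$ with $1\le t\le2$ and $y$ in one of the $N(h)$ sets. Group the points according to that set and to the value of $t$ up to $1/h$. Within a group, the functions $t\mapsto F(\psi^tz)$ are $O(1/h)$-close in $C^1$ on $[-1,h/2]$, for each fixed $F\in\F$. Discard $z$ if, in the time interval $[-1,2H+4]$, its orbit meets either of the following:
\begin{itemize}
\item a point with $F_0=\alpha$ and $|F_0'-b|\le h^{-1/2}$;
\item the end of a gap whose length is within $h^{-1/2}$ of $\Delta\Z$.
\end{itemize}
This removes measure $O(Hh^{-1/4})$. For the remaining points of a group, the crossings correspond to each other with time errors $O(1/h)$, and the numbers of inserted points agree. Hence the first $H$ return times agree up to $O(1/h)$, which proves the claim.

By Fubini and Borel--Cantelli again, there is a number $\xi_f$ such that $\{\dist(f+\xi_f,2^{-s}\Z)\le2^{-5s}\}$ has measure at most $2^{-3s}$ for large $s$. Partition $Z$ by the value of $\lfloor2^s(f+\xi_f)\rfloor$. These partitions increase with $s$. By the claim with $H=2^{5s}$, at most $\exp(2^{o(s)})$ names of length $2^s$ cover all but $2^{1-2s}$ of $Z$. Let $\PP_s$ be the join of these partitions for $\varrho$ and the first $j(s)$ members of $\F$, where $j(s)\to\infty$ slowly enough. This gives generation, (1) and (2).

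If some $\PP_s$ has aperiodic names, we join it to the earlier partitions and obtain (3). Otherwise $T$ is an odometer. It then has nested sets $Z_i$ with constant return times $\pi_1<\pi_2<\cdots$, whose towers generate. Let $E=\bigcup_{i\text{ odd}}(Z_i\setminus Z_{i+1})$. This set belongs to no finite factor, so its names are aperiodic. If $\pi_i\le H<\pi_{i+1}$, a name of length $H$ is determined by a residue modulo $\pi_i$ and by the position and symbol of at most one visit to $Z_{i+1}$. So there are $O(H^2)$ names, and we may join $\{E,Z\setminus E\}$ to every $\PP_s$.
\end{proof}

Arbitrary Rokhlin towers would carry too much information. We obtain suitable ones by the recompression technique of Je\.z \cite{Je}.

\begin{lem}\label{lem.markers}
There are sets $Z=E_0\supset E_1\supset\cdots$ such that $E_n$ has measure at most $(7/8)^n$ and return time at most $2^n$. Call an orbit piece between consecutive visits to $E_n$ an $n$-block. The $\PP_1$-name of an $n$-block determines its division into $i$-blocks for all $i\le n$.
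\end{lem}
\begin{proof}
We pass from $E_n$ to $E_{n+1}$ by joining disjoint pairs of adjacent blocks. Suppose first that at least half of the boundaries, in measure, separate blocks with equal names. Maximal runs of equal names are finite by aperiodicity. In each run, join the first block to the second, the third to the fourth, and so on. This removes at least a quarter of the boundaries.

Otherwise, choose a set $S$ of names, and join a block to its successor if the first name is in $S$ and the second is not. A random $S$ removes each boundary between different names with probability $1/4$. So some $S$ removes at least $1/8$ of all boundaries.

The ends of an $n$-block survive all earlier steps. In particular, at a step of the first kind, a run entering the block from the left has an even number of members outside it. Thus the rules, applied to the finite name of the block, reproduce its actual division.
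\end{proof}

\begin{pro}\label{pro.towers}
Fix $C_*$ and let $A$ be large. For $m\ge2$ and each choice of $h_m\in[1,C_*H_m]$ there are $B_m,\sigma_m,\ell_m$, depending only on $m$ and $h_m$, as follows. Let $p_m$ be the law of $\ell_m$. Then {\bf(P1)} and {\bf(P3)} hold, and uniformly in the choices:
\begin{enumerate}
\item at most $\exp(H_m^{o(1)})$ labels carry all but $O(1/H_m)$ of $p_m$;
\item if $\gamma\ge0$, $J_m\ge1$ and $\gamma+(J_m+1)h_m\le h_{m+1}$, there are $o_m$ with values in $[\gamma,\gamma+h_m]$ and $\ch_m$ for which {\bf(P2)} holds at level $m$ with
\[
e_m=O(1/H_m+1-J_mh_m/h_{m+1}).
\]
\end{enumerate}
\end{pro}
\begin{proof}
Let $n_m$ be the least integer with $(7/8)^{n_m}\le H_{m+1}^{-2}$, and put $s_m=3n_m=O(\log H_m)$. An {\it $m$-segment} is the piece of a flow orbit lying over an $n_m$-block, and its name is the $\PP_{s_m}$-name of that block. The name determines the times of all visits to $Z$, counted from the start of the segment, with error at most $2^{n_m-s_m}\le1/H_m$.

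Cut each $m$-segment from its start into pieces of length $h_m$, and discard the incomplete last piece. Let $B_m$ be the set of initial points of the pieces and $\sigma_m$ its normalized flux. Label a piece by the name of its segment and its index in that segment. The pieces cover measure $1-O(1/H_m)$, which gives {\bf(P1)}.

Write a point of the special flow as $(z,\tau)$ with $0\le\tau<\varrho(z)$. Outside a set of measure $o(1)$, the label and the time within the piece determine the $\PP_{s_m}$-atom of $z$, and determine $\tau$ up to $o(1)$. Since the partitions generate, {\bf(P3)} follows.

The segments starting in the exceptional set of Lemma \ref{lem.section}(2) cover measure $O(2^{n_m-s_m})$. The names of the others are prefixes of $\exp(2^{o(s_m)})$ words, and there are $O(4^{n_m})$ choices of length and index. This proves (1).

For (2), discard the pieces of level $m+1$ that contain a visit to $E_{n_m}$ or come within time $1$ of one. Their relative measure is $O(1/H_{m+1})$. Every other piece lies inside one $m$-segment. By Lemma \ref{lem.markers}, its label determines the name of that segment. It also determines, up to $1/H_{m+1}$, the time elapsed since the start of the segment.

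For each label take one remaining piece, if there is one. Use its first $J_m$ pieces of level $m$ starting at time $\gamma$ or later to define $o_m$ and $\ch_m$. For every remaining $y$ with this label, let $y_j$ be the initial points of the pieces with the same indices. Make arbitrary choices in all other cases. The maps $y\mapsto y_j$ preserve flux and have disjoint images on the remaining set. Since $B_i$ has flux $(1-O(1/H_i))/h_i$, the assertion about the law of $y_j$ follows.
\end{proof}

\section{Construction of $X$}\label{sec.X}
We rescale Theorem \ref{thm.box} to any rectangular box of volume $v$ and any flux $\varphi$. This multiplies transit times by $v/\varphi$.

A box $\mathcal C$ is {\it returning} for a vector field, with flux $1/H$ and return time $\theta:Q\to(0,\infty)$, if the following hold. On $\mathcal C$ the field is vertical, with plain profiles and flux $1/H$. Almost every orbit leaving the top with flux coordinate $u$ next meets $\mathcal C$ after time $\theta(u)$, in the bottom and with the same coordinate $u$. These orbit segments fill $M\setminus\mathcal C$ up to a null set.

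\begin{lem}\label{lem.start}
There are a function $W$, a smooth positive volume on $M$, a volume preserving $C^\infty$ field $X_1$, and a box $\mathcal C_1$ in a volume preserving chart, such that $\mathcal C_1$ is returning with flux $1$ and with a return time $\theta_1$ of finite depth.
\end{lem}

We prove this at the end of Section \ref{sec.box}. Let $V=\vol(M)$. Divide each side of $\mathcal C_m$ into three equal parts, and let $\mathcal C_{m+1}$ be the central box. The rest of $\mathcal C_m$ consists of the {\it lower box}, the {\it upper box}, and $3^d-1$ {\it side boxes} at the height of $\mathcal C_{m+1}$. Put
\[
\gamma_m=\tfrac12c_0\,\vol(\mathcal C_{m+1})H_m .
\]
In Steps 1--3, the constants $C$ do not depend on $m$ or $A$. We fix $A$ so large that, for all $m$, the numbers $Ck_m^{-1/2}$ are less than $1/10$ and
\begin{equation}\label{eq.room}
CH_m\le\sqrt{k_m}\,H_m\le\gamma_{m+1}/20 .
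\end{equation}

We construct volume preserving fields $X_m$ for which $\mathcal C_m$ is returning with flux $1/H_m$ and return time $\theta_m$ of depth $D_m<\infty$. In particular
\begin{equation}\label{eq.kac}
\int_Q\theta_m\le VH_m .
\end{equation}
For $m\ge2$ we also carry along a height $h_m\in[1,CH_m]$, a labeling $\ell_m:Q\to\A_m$, and a function $c_m^+:Q\to[\gamma_m,1.1\gamma_m]$. The last two are constant on cubes of some order $I_{m-1}$. We require
\begin{equation}\label{eq.conc}
|\theta_m-(h_m-3\gamma_m)|\le\gamma_m/4\quad\text{outside a set of measure }Ck_{m-1}^{-1/2}.
\end{equation}
Set $I_0=1$, $c_1^+=\gamma_1$ and $c_2^+=\gamma_2$. We now pass from $m$ to $m+1$, writing $k=k_m$.

\subsection*{Step 1: nominal times}
By the definition of depth, there is a function $\bar\theta\ge0$, constant on cubes of order $O(D_m\log k)$, with $|\theta_m-\bar\theta|\le k^{-2}$ outside a set of measure $k^{-2}$. Let $I$ be the maximum of this order, $I_{m-1}$ and $Am$.

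Call a cube of order at least $I$ {\it good} if $m\ge2$ and $|\bar\theta-(h_m-3\gamma_m)|\le\gamma_m/3$ on it. Let $1-\delta_m$ be the measure of the union of the good cubes. Then $\delta_m\le Ck_{m-1}^{-1/2}$ for $m\ge2$. Define
\[
c_m^-=\begin{cases}h_m-\gamma_m-c_m^+-\bar\theta&\text{on good cubes},\\ \gamma_m&\text{elsewhere},\end{cases}
\qquad \tau=c_m^++\bar\theta+c_m^-+\gamma_m .
\]
Then $\gamma_m/2\le c_m^-\le2\gamma_m$, and $\tau=h_m$ on good cubes. The number $\tau(u)$ is the intended duration of one turn through the upper box, the exterior of $\mathcal C_m$, the lower box and a side box.

Call a cube {\it heavy} if $\tau>\sqrt kH_m$ on it. By \eqref{eq.kac}, heavy cubes have total measure at most $Ck^{-1/2}$, and the integral of $\tau$ over the others is at most $CH_m$.

\subsection*{Step 2: the permutation}
Let $q_0,\dots,q_{k-1}$ be the homotheties of positive ratio from $Q$ onto the cubes of order $Am$, with $q_0(Q)=(1/2,1/2+2^{-Am})^d$. Consider an array whose rows are the cubes $v$ of order $I$ and whose columns are $j=0,\dots,k-1$. A permutation $g$ of order $I+Am$ is a filling of this array: position $(v,j)$ receives the cube $g(q_jv)$.

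Reserve a fraction $\eta\le Ck^{-1/2}$ of the rows, and fill them with all the heavy cubes and some others. Put
\[
J_m=\max\{0,\lfloor(1-\delta_m-\eta)k\rfloor\}.
\]
Enough good cubes remain to fill the first $J_m$ columns of the unreserved rows. Fill the other positions column by column, in increasing order of $\tau$. By telescoping, the sums of $\tau$ along two unreserved rows differ by at most $\sqrt kH_m$.

Let $S$ be one of these sums and put $h_{m+1}=S+3\gamma_{m+1}$. Then
\begin{equation}\label{eq.heights}
J_mh_m+3\gamma_{m+1}\le h_{m+1}\le CH_{m+1},
\end{equation}
where $J_1h_1$ is read as zero. Proposition \ref{pro.towers} now supplies $\A_{m+1}$ and $p_{m+1}$. For $m\ge2$ it also supplies $o_m$ and $\ch_m$, with $\gamma=\gamma_{m+1}$.

Identify $Q$ with $[0,1]$, modulo null sets, by interleaving binary digits. Cubes become dyadic intervals, and each $q_j$ becomes an affine map of slope $1/k$. Round every $p_{m+1}(a)$ down to a multiple of $2^{-dI}$. By Proposition \ref{pro.towers}(1), the total loss is $O(1/H_{m+1})$ once we increase $I$ by $H_m^{o(1)}$. We subdivide the array accordingly, which changes no row sum, and put $I_m=I+Am$.

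Choose consecutive intervals $\Lambda_a$ of the rounded lengths, starting at $0$. Set $\ell_{m+1}=a$ on $\Lambda_a$, and use any fixed label on the remainder. For $m\ge2$, set $c^+_{m+1}=o_m\circ\ell_{m+1}$. It has the required range by \eqref{eq.room}.

If $m\ge2$, we adjust the filling to the labels. To each pair $(a,j)$ with $a\in\A_{m+1}$ and $j<J_m$, assign a map
\begin{equation}\label{eq.served}
\Lambda_a\ni v\longmapsto v/k+b_m(a,j).
\end{equation}
Choose the constants so that, for each $a'\in\A_m$, the images for the pairs with $\ch_m(a,j)=a'$ are placed consecutively from the left end of $\Lambda_{a'}$. Call a position $(v,j)$ {\it served} if $j<J_m$, the row $v$ is unreserved and lies in some $\Lambda_a$, and its image under \eqref{eq.served} is a good cube inside $\Lambda_{\ch_m(a,j)}$.

Distinct served positions have distinct images. So we can permute the good cubes of the array in such a way that every served position receives its image. This changes no row sum. Let $g_m$ be the resulting permutation; for $m=1$ we keep the first filling.

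\subsection*{Step 3: the vector field}
Let $U$ be the $d$-tuple of profiles with weights $(1/2,\,2^{-Am},\,1/2-2^{-Am})$. In the middle third of $\mathcal C_m$, the field $X_U$ with flux $1/H_m$ consists of $3^d$ plain vertical fields. The one in $\mathcal C_{m+1}$ carries the flux coordinates $q_0(Q)$ and has flux $1/H_{m+1}$. We keep it.

In the other boxes we apply Theorem \ref{thm.box}, with $R=m$ and $K=K_m=k^2mI_m$, as follows. Let $\rho$ be the cyclic permutation $q_jv\mapsto q_{j+1}v$, with indices modulo $k$.
\begin{itemize}
\item The lower box goes from plain profiles to $U$, with holonomy $\rho g_m^{-1}$ and time $c_m^-$.
\item Each side box has plain profiles, identity holonomy and time $\gamma_m$.
\item The upper box goes from $U$ to plain profiles, with holonomy $g_m$ and time $c_m^+\circ g_m$.
\end{itemize}
After rescaling, these times lie in $[1/K_m,c_0]$, because each side box carries a fraction at least $1/k$ of the flux. Outside $\mathcal C_m$ we keep $X_m$. This defines a smooth volume preserving field $X_{m+1}$.

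An orbit leaving $\mathcal C_{m+1}$ with coordinate $v$ leaves $\mathcal C_m$ successively with the coordinates
\[
v_j=g_m(q_jv),\qquad j=0,\dots,k-1,
\]
and then enters $\mathcal C_{m+1}$ with coordinate $v$. Thus $\mathcal C_{m+1}$ is returning.

Outside a set of $v$ of measure $C/k$, every passage on this route takes its nominal time up to $k^{-2}$. For such $v$ in an unreserved row,
\[
|\theta_{m+1}(v)-S|\le\sqrt kH_m+\gamma_m+1\le\gamma_{m+1}/4 .
\]
This is \eqref{eq.conc} for $m+1$.

\subsection*{Step 4: convergence}
From here on, constants may depend on $A$. The following rules are immediate from the definition of depth.
\begin{itemize}
\item If $f$ has depth $D$ and $g$ preserves measure and has depth $D'$, then $f\circ g$ has depth at most $2(D+D')$.
\item A sum of $n\ge2$ functions of depth $D$ has depth $O(D\log n)$.
\item Precomposition with a $1$-Lipschitz affine injection $Q\to Q$ of Jacobian at least $1/k$ multiplies the depth by $O(\log k)$.
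\end{itemize}
A permutation of order $I$ has depth $O(I)$, and $\theta_{m+1}$ is a sum of fewer than $4k_m$ passage times. By Theorem \ref{thm.box}(4),
\[
I_m\le I_{m-1}+CmD_m+N_m,\qquad
D_{m+1}\le Cm^2\bigl(D_m+mI_m\log^2K_m+m^2\bigr),
\]
where $N_m=H_m^{o(1)}$ may be taken nondecreasing and at least $3$.

Put $x_m=\log(D_m+I_{m-1}+N_m)$. Then
\[
x_{m+1}\le\max\{x_m+2\log x_m+C\log(2m),\ \log N_{m+1}\}+1 .
\]
Induction first gives $x_m=O(m^2)$. Substituting this bound gives
\[
x_m\le\log N_m+O(m\log m)=o(m^2).
\]
Hence $K_m=H_m^{o(1)}$. For fixed $r$ and $m\ge r$, Theorem \ref{thm.box}(3) yields
\[
\|X_{m+1}-X_m\|_{C^r}\le H_m^{-1}(3^mK_m)^{C_r'}=H_m^{-1+o(1)} .
\]
So $X_m$ converges in $C^\infty$ to a volume preserving field $X$. It equals $X_m$ outside $\mathcal C_m$, and the boxes shrink to a singularity of $X$.

\section{The towers of $X$}\label{sec.verify}
We have $1-J_m/k_m=O(k_{m-1}^{-1/2})$, and $h_m/H_m$ is bounded. Hence the products
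\[
\prod_{m=2}^{N-1}\frac{J_mh_m}{h_{m+1}}=\frac{h_2/H_2}{h_N/H_N}\prod_{m=2}^{N-1}\frac{J_m}{k_m}
\]
are bounded away from zero. Their factors are at most $1$ by \eqref{eq.heights}, so \eqref{eq.scheme} holds. We have constructed a scheme, and $\psi$ follows it by Proposition \ref{pro.towers}. Let $e_m$ be its summable errors.

It remains to show that the flow $\phi$ of $X$ follows this scheme. Let $y_m(u)$ be the point in the bottom of the upper box of $\mathcal C_m$ with flux coordinate $g_m^{-1}u$. Its orbit leaves $\mathcal C_m$ with coordinate $u$. As base we take $y_m(Q)$, identified with $Q$, with Lebesgue measure and the labeling $\ell_m$.

\begin{proof}[Proof of {\bf(P1)}]
The assertion about labels follows from the choice of the $\Lambda_a$. Let $G_m$ be the set of $u$ in good cubes for which the passages through the upper box, the exterior and the lower box take their nominal times up to $k_m^{-2}$. Its measure tends to $1$.

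On $G_m\times[0,h_m-\gamma_m-1]$, the map $(u,t)\mapsto\phi^ty_m(u)$ is injective and carries $H_m^{-1}du\,dt$ to volume. By \eqref{eq.heights}, $h_m/H_m$ is bounded below, so $\gamma_m/h_m\to0$. It therefore suffices to show that the volume of the image tends to $V$.

The image contains all return segments of $\mathcal C_m$ with coordinate in $G_m$. Fix $i<m$. For any measurable $E\subset Q$ and any level $n$, the set $\bigcup_jg_nq_j(E)$ has the same measure as $E$. So the part of $M\setminus\mathcal C_i$ missed by the image lies on return segments of $\mathcal C_i$ whose coordinates form a set of measure $1-|G_m|$. Since $\theta_i$ is integrable, the volume of this part tends to zero as $m\to\infty$. Finally, $\vol(\mathcal C_i)\to0$.
\end{proof}

\begin{proof}[Proof of {\bf(P2)}]
Use the maps $v\mapsto v_j$. For uniform $j<J_m$, the law of $v_j$ has density at most $k_m/J_m$. So its distance from Lebesgue measure is summable.

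By {\bf(P2)} for $\psi$, if $a$ has law $p_{m+1}$, then the law of $\ch_m(a,j)$ is within $O(e_m)$ of $p_m$. Hence the images \eqref{eq.served} overflow their intervals $\Lambda_{a'}$ by a total length $O(e_m+1/H_m)$. The probability that $(v,j)$ is not served is therefore $O(e_m+1/H_m+k_{m-1}^{-1/2})$, which is summable. At a served position, $\ell_m(v_j)=\ch_m(\ell_{m+1}(v),j)$.

Outside a set of $v$ of measure $k_{m+1}^{-2}$, the orbit of $y_{m+1}(v)$ reaches $y_m(v_0)$ at time $o_m(\ell_{m+1}(v))$, up to $k_{m+1}^{-2}$. In an unreserved row the first $J_m$ entries are good. So outside a further set of measure $O(k_m^{-1/2})$, the orbit reaches $y_m(v_j)$ after the additional time $jh_m+O(1/k_m)$. All these errors are summable.
\end{proof}

\begin{proof}[Proof of {\bf(P3)}]
By {\bf(P1)}, we may assume that $F$ is continuous. Use \eqref{eq.descent} and \eqref{eq.descent2} between levels $m<N$. With probability $1-o(1)$ as $m\to\infty$, all positions met are served. By \eqref{eq.served}, the coordinate $u^{(m)}\in[0,1]$ is then determined by $a_N$ and the $j_i$ up to $H_m/H_N$.

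Thus $(a_N,t)$ determines $t_m$, and it determines $u^{(m)}$ with an error that tends to zero as $N\to\infty$. Moreover, on this event,
\[
F(\phi^ty_N(u))=F(\phi^{t_m}y_m(u^{(m)}))+o(1).
\]
For fixed $m$, approximate $(u,t)\mapsto F(\phi^ty_m(u))$ in $L^1$ by a continuous function on $[0,1]\times[0,h_m]$ with the same bound. Letting $N\to\infty$ and then $m\to\infty$ proves {\bf(P3)}.
\end{proof}

This proves Proposition \ref{pro.main}, given Theorem \ref{thm.box} and Lemma \ref{lem.start}.

\section{Proof of Theorem \ref{thm.box}}\label{sec.box}
We first construct the orbits and then their speed. Let $\beta$ be a closed $d$-form on $\R^d\times[0,1]$, and let $\omega$ be its coefficient of $dx_1\wedge\dots\wedge dx_d$. For every positive density $\mu$, the form $\beta$ is the flux form of a field that preserves $\mu\,dx\,dt$ and has vertical component $\omega/\mu$. The orbits do not depend on $\mu$.

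\subsection*{Gates}
A {\it tube} over a rectangle in $Q$ is a form $w\,dU_1\wedge\dots\wedge dU_d$, where $w>0$ and the $U_i(x_i)$ are profiles rescaled to the sides of the rectangle. Fix a smooth increasing bijection $b$ of $[0,1]$ that is flat at both ends. To {\it reshape} a plain tube into profiles $U_i$, we use the closed form
\[
w\,dU_1^t\wedge\dots\wedge dU_d^t,\qquad U_i^t(x_i)=(1-b(t))W(x_i)+b(t)U_i(x_i),
\]
where $d$ also acts on $t$. The reverse reshaping is defined likewise. The flux coordinates $U_i^t$ are constant along orbits, and $\omega>0$ inside the rectangle for $0<t<1$.

\begin{lem}\label{lem.nondeg}
Let $\Sigma$ be the set of partial sums of the weights of a profile $U$, including $0$ and $1$. Then $\partial_xU^t\ge c\,\dist(U^t,\Sigma)$, where $c>0$ depends only on $W$.
\end{lem}
\begin{proof}
Convexity gives $W'\ge\min(W,1-W)$. Hence $U'\ge\dist(U,\Sigma)$. Also, every profile satisfies $U'\ge U$ on $[0,1/8]$ and $U'\ge1-U$ on $[7/8,1]$, and these two inequalities pass to convex combinations. On $[1/8,7/8]$ we have $W'\ge c$, with $c\le1$. There
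\[
\partial_xU^t\ge c(1-b)+b\,\dist(U,\Sigma)\ge c\,\dist(U^t,\Sigma).\qedhere
\]
\end{proof}

We use the following {\it gates} and their inverses. Each starts and ends with the plain tube over $Q$.

\smallskip
(G1) {\it The baker's map, moving the first binary digit of $u_1$ to the front of $u_i$.} Reshape the $x_1$-profile to the weights $(1/2,1/2)$. This produces two plain tubes side by side. Reshape the $x_i$-profile of the left one to $(1,0)$ and that of the right one to $(0,1)$. In the $(x_1,x_i)$-plane they now occupy $[0,1/2]^2$ and $[1/2,1]^2$. Regard them as tubes over $[0,1]\times[0,1/2]$ and $[0,1]\times[1/2,1]$, and reshape their $x_1$-profiles to plain. Their union is one tube with $x_i$-weights $(1/2,1/2)$, which we reshape to plain.

\smallskip
(G2) {\it The exchange of two adjacent dyadic slabs of $u_1$-width $2^{-2d-2}$.} Reshape the $x_1$-profile so that the two slabs become adjacent tubes, among at most four. Inside their union, perform the two middle steps of (G1), with $i=2$. Then reverse these two steps, with the $x_1$-weights $(1,0)$ and $(0,1)$ interchanged. The two tubes have changed places and kept their own flux coordinates. Finally, reshape to plain.

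\smallskip
(G3) {\it The time-one map of a volume preserving flow $S^s$ on $Q$}, whose generator is supported in $(1/8,5/8)^d$ and has $C^r$ norm $O_r(1)$ for $r\le R+2$. Here $\beta$ is the pullback of $du_1\wedge\dots\wedge du_d$ by
\[
(x,t)\mapsto S^{-b(t)}(W(x_1),\dots,W(x_d)).
\]

We also count as gates a vertical field $X_U$, which we call {\it straight}, and a single reshaping over $Q$.

In every gate, $\beta$ has $C^r$ norm $O_r(1)$ for $r\le R$, and the crossing orbits fill the box up to a null set. By Lemma \ref{lem.nondeg}, every gate has the following property.
\begin{enumerate}
\item[\bf(G)] There are boundedly many hyperplanes in $Q$ such that, if the entering coordinate $u$ is at distance at least $\delta$ from them, then $\omega\ge c\delta^d$ along the orbit. On this set of $u$, the position of the orbit at each height is $C/\delta$-Lipschitz in $u$.
\end{enumerate}

Treating binary digits as tapes in a smooth flow goes back to Moore \cite{Moore}. In the next lemma, a table is stored in a smooth map of tiny amplitude and is read by a commutator, in the spirit of Barrington \cite{Ba}.

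\begin{lem}\label{lem.circuit}
Every permutation of order $I$ is a product of at most $(2IR)^C$ gates, and each partial product has depth $O(IR)$.
\end{lem}
\begin{proof}
Put $L=(R+2)(dI+3)$. Boundedly many gates (G2) realize any bijection of the values of the first $2d+2$ digits of $u_1$. The gate (G1) shifts the two-sided sequence of digits of $(u_1,u_i)$. Together they interchange any two of the first $L$ digits of the coordinates in $O(L)$ steps. So $O(L^2)$ gates rearrange these digits arbitrarily, or apply any bijection to the values of $2d+2$ of them. The partial products are affine on cubes of order $O(L)$, with slopes at most $2^{O(L)}$. They therefore have depth $O(L)$.

By the theorem of Bene\v s \cite{Be}, every permutation of $\{0,1\}^n$ is a product of $2n-1$ maps, each of which adds to one digit, modulo $2$, a function of the other digits. We apply this with $n=dI$. After rearranging digits, it suffices to realize
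\begin{equation}\label{eq.xor}
y\mapsto y+f(x)\pmod 2,
\end{equation}
where $f:\{0,1\}^{dI-1}\to\{0,1\}$ is arbitrary, the digits of $u_1$ begin with $(z,z',x,p)$, and $y$ is the $L$th digit of $u_2$. All other digits must stay unchanged.

Choose a smooth function $\tilde f(u_1)$ that equals $f(x)$ where $p=0$ and has $C^r$ norm $O_r(2^{r(dI+2)})$. Let $\chi$ be a cutoff supported in $(1/8,5/8)^d$ and equal to $1$ on $[3/16,9/16]^d$. In the $(u_1,u_2)$-planes, the Hamiltonian
\[
2^{-L}\chi(u)\int_0^{u_1}\tilde f
\]
generates a gate $S$ of type (G3). Where $\chi=1$, its vector field is $2^{-L}\tilde f(u_1)\partial_{u_2}$.

Let $P$ be the set where every coordinate begins with the digits $01$ and $p=y=0$. On $P$, the map $S$ replaces $y$ by $f(x)$ and changes no other digit. Let $\pi$ be the involution that exchanges $P$ with the set $P'$ obtained by changing $z$ to $1$. It involves $2d+2$ digits, and $P'$ is disjoint from the support of $S$. Hence $S\pi S^{-1}$ exchanges $S(P)$ with $P'$ and is exactly the identity elsewhere.

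Consider the $2d$ digits other than $z$ and $y$ that occur in the definition of $P$. If they have the values prescribed there and $f(x)=1$, then $\pi S\pi S^{-1}$ acts as a $3$-cycle on the four values of $(z,y)$. Otherwise it acts as the identity.

The flip of $y$ is an even permutation of these four values. It is therefore a product of two conjugates of the $3$-cycle. Conjugating further by flips of the $2d$ digits, and multiplying over all their values, we obtain \eqref{eq.xor}.

A partial product either is of the piecewise affine kind above, or contains one unmatched factor $S^{-1}$ between two maps of that kind. In both cases its depth is $O(L)$.
\end{proof}

\subsection*{The orbits}
Write
\[
c=\frac1K+\sum_{l=1}^K2^{-l}1_{S_l}+\e,\qquad 0\le\e\le2^{-K},
\]
where each $S_l$ is a union of cubes of order $I$. It is empty if $2^{-l}>c_0$. We stack the following gates.
\begin{enumerate}
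\item A straight gate with profiles $U^-$, and a reshaping to plain.
\item For each nonempty $S_l$: a product mapping $S_l$ onto $\{u_1<|S_l|\}$, a straight gate, and the inverse product. The first product is a permutation of order $I$ followed by a transfer of the $dI$ digits to $u_1$.
\item The permutation $g$, a reshaping to $U^+$, and a straight gate.
\end{enumerate}
By Lemma \ref{lem.circuit}, there are at most $K^C$ gates. Compress them to equal heights of total height $1$. The resulting form $\beta$ satisfies assertion (1), and its $C^r$ norm is at most $K^{C_r}$ for $r\le R$. The coefficient $\omega$ is not rescaled. So $\omega$ and $\partial_x\omega$ are bounded by a constant, and $\int\omega\,dx=1$ at each height.

\subsection*{The speed}
We call a function {\it controlled} if its $C^r$ norm is at most $K^{C_r}$ for $r\le R$. By {\bf(G)}, we can choose $\delta=K^{-C}\le K^{-3}$ so that the orbits along which $\omega\ge\delta$ have measure at least $1-1/(2K)$.

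Take a controlled function $G$ with $\delta/(2K)\le G\le1$ on the range of $\omega$, such that $G(\omega)=1$ for $\omega\le\delta/2$ and $G(\omega)=\omega/K$ for $\omega\ge\delta$. This is possible because $1/K\le c_0$, and we take $c_0$ so small that $c_0\sup\omega\le1/2$. With the density $G(\omega)$, the orbits just mentioned have transit time exactly $1/K$. The set $\{\omega\ge\delta\}$ has volume bounded below, so $\int G(\omega)\le1-c_1$ for a constant $c_1>0$. We require $c_0<c_1/2$. We now modify this density three times.

First, in the straight gate belonging to $S_l$, we add
\[
2^{-l}\,b_l(t)\,\chi_l(W(x_1))\,G_1(\omega).
\]
All factors are nonnegative and controlled. The bump $b_l$ is supported in that gate and has integral $1$. The function $\chi_l\le1$ equals the indicator of $[0,|S_l|]$ outside an interval of length $\delta$. Finally, $G_1(\omega)\le\omega$ equals $\omega$ for $\omega\ge\delta$ and vanishes for $\omega\le\delta/2$. The total added mass is at most $2c_0$. Outside a set of measure $1/K$, the transit time is now $c-\e$.

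Second, in the first and last gates, we add $(\zeta(t)-\tilde\zeta(t))(1-G(\omega))$. Here $0\le\zeta\le1$ equals $1$ near the end of the box. The function $\tilde\zeta$ has the same integral, has support disjoint from that of $\zeta$, and satisfies $0\le\tilde\zeta\le\delta/(4K)$. Both can be chosen controlled. Since these gates are straight, neither the total mass nor any transit time changes.

Third, we add a controlled nonnegative bump that brings the total mass to $1$. We place it in the interior of the box, within distance $\delta/C$ of the side boundary, where $\omega<\delta/2$.

The result is a controlled density $\mu\ge\delta/(4K)$ of mass $1$, equal to $1$ near the boundary. The field defined by $\beta$ and $\mu$ satisfies (1) and (2).

The time spent in one gate is $\int\mu/\omega\,dt$ along the orbit. By {\bf(G)}, it has depth $O(\log K)$ as a function of the coordinate on entering that gate. Lemma \ref{lem.circuit} and the rules for depth in Step 4 of Section \ref{sec.X} now give (4).

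\subsection*{Straightening the density}
We follow Moser's argument \cite{Mo} and keep track of the bounds. Write $x_{d+1}=t$. Choose a controlled bump $\chi\ge0$ on $(0,1)$ with integral $1$ and $(\sup\chi)^{d+1}\le1+\delta/(8K)$. Put
\[
\mu_i=1+\chi(x_1)\cdots\chi(x_i)\int(\mu-1)\,dx_1\cdots dx_i,\qquad 0\le i\le d+1 .
\]
Then $\mu_0=\mu$ and $\mu_{d+1}=1$. Each $\mu_i$ is controlled, is at least $\delta/(8K)$, and equals $1$ near the boundary.

The densities $\mu_{i-1}$ and $\mu_i$ have the same integral on each line in direction $x_i$. Monotone rearrangement along these lines is thus a diffeomorphism carrying $\mu_{i-1}$ to $\mu_i$, equal to the identity near the boundary. By implicit differentiation, it and its inverse are controlled.

Push the field forward by these $d+1$ diffeomorphisms. It becomes divergence free and satisfies (3), while its holonomy and transit times stay the same. This proves Theorem \ref{thm.box}. \qed

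\begin{proof}[Proof of Lemma \ref{lem.start}]
We transplant a sufficiently flat field, as Katok does in \cite{Ka}. The complement of a cut locus in $M$ has full measure and is diffeomorphic to $\R^{d+1}$. Removing a subspace of codimension two, we get a diffeomorphism $\Psi$ from $Q\times\R/\Z$ onto an open set of full measure.

Around $Q\times\R/\Z$, stack gates (G1) and (G2) that permute the $4^d$ cubes of order $2$ cyclically. Follow them by a reshaping to four equal weights in each coordinate, a straight gate, and the reverse reshaping. Let $\mathcal C_1$ be the part of the straight gate over $[1/4,1/2]^d$, and multiply $\beta$ by $4^d$. Choose a volume on $M$ whose density $\mu$ in the chart $\Psi$ equals $1$ near $\mathcal C_1$. The list of gates, $\mathcal C_1$ and $\mu$ do not depend on $W$. For the field defined by $\beta$ and $\mu$, the box $\mathcal C_1$ is returning with flux $1$.

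It remains to choose $W$. At distance $x$ from $\partial Q$, each derivative of $\beta$ is bounded by a constant times finitely many derivatives of $W$, evaluated at bounded multiples of $x$. Near $0$, take for $W''$ a positive sum of bumps with supports shrinking to $0$. If their coefficients decrease fast enough, all derivatives of the field on $M$ tend to zero at the boundary of the image of $\Psi$. Its extension by zero is then a smooth volume preserving field $X_1$.

An orbit as in {\bf(G)} stays at distance at least $W^{-1}(\delta)/C$ from $\partial Q$. If the coefficients decrease fast enough, the $C^1$ norm of $\mu$ on that region is $O(1/\delta)$. Then {\bf(G)} shows that the time spent in each gate has finite depth.These gates have finite depth themselves. The return time $\theta_1$ is a finite sum of their times, composed with products of gates and affine maps. So $\theta_1$ has finite depth.
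\end{proof}

\end{document}
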